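\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\def \x {\times}
\def \eu{{\text{e}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Round handles and twisted doubles]{Round handles and $4$-manifolds as twisted doubles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed oriented smooth $4$-manifold is a twisted double, that is, the union of a compact manifold and its mirror image, if and only if its signature vanishes. This is the four-dimensional case of a theorem of Winkelnkemper, and it holds for every fundamental group. The half can be taken to be a $2$-handlebody with hyperbolic boundary, and the gluing map a free isometry of order four, whereas order two is not possible in general. Moreover, any finitely many signature zero $4$-manifolds with the same Euler characteristic are obtained from a single half by odd powers of a single isometry. The proofs rest on configurations of spheres that resemble five-dimensional round $2$-handles.
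\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

A Heegaard splitting presents a closed oriented $3$-manifold as two copies of one handlebody. In any dimension, a closed manifold of the form $W \cup_\varphi -W$, where $\varphi$ is an orientation preserving self-diffeomorphism of $\partial W$, is called a \emph{twisted double}. Its signature vanishes by Novikov additivity, and it is an old problem to decide when the converse holds. After early results of Smale \cite{Sm}, the answer in high dimensions came from open books, which split into two diffeomorphic halves along a pair of pages. By the work of Winkelnkemper, Lawson and Quinn \cite{Wi, La, Q}, every closed oriented manifold of odd dimension is a twisted double, and so is every simply-connected one of dimension at least five and signature zero; see \cite{R} for the history.

The high-dimensional proofs depend on the Whitney trick, and to our knowledge the smooth four-dimensional case has remained open, even for simply-connected manifolds. Open books cannot settle it. Kastenholz showed that a $4$-manifold with an open book has zero simplicial volume \cite{Ka}, which excludes many manifolds of signature zero (see also \cite{LS}). The closest splitting theorems we know in this dimension are those of Akbulut and Matveyev \cite{AM} and of Baykur \cite{B1}. They cut any closed oriented $4$-manifold into two Stein pieces, but the pieces need not be diffeomorphic.

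Our goal is to prove the converse in dimension four, with no assumption on the fundamental group: \textit{a closed connected oriented smooth $4$-manifold is a twisted double if and only if its signature is zero.} A special case of the configurations we use appears in the description of round handles that Baykur gave in his study of broken Lefschetz fibrations \cite{B2}. There an untwisted round $k$-handle is a $k$-handle together with a $(k+1)$-handle that passes over it twice, with opposite signs. When the pair is treated as one unit, its two ends are seen to be made of the same pieces. Baykur and Sunukjian used this in dimension five to join $4$-manifolds by sequences of torus surgeries \cite{BS}. For our problem a sequence of regluings is not enough, and we need a single one. We obtain it from configurations whose signs cancel, as in a round handle, but which have any number of handles and of passes.

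In Section \ref{blocks} we introduce these configurations, called \emph{round blocks}. We show that a round block can be given a free cyclic symmetry, so that its ends differ by a periodic regluing of one submanifold (Proposition \ref{symmetry}). We then show that every $4$-manifold of signature zero is the union of two ends of a round block (Proposition \ref{existence}).

In Section \ref{constructions} we turn such a union into a twisted double, by moving the reglued submanifold of each end to the opposite side (Proposition \ref{exchange}). The halves obtained this way are disconnected. Two equivariant modifications make them connected $2$-handlebodies with hyperbolic boundary.

In Section \ref{applications} we prove the main results. Any $k$ closed oriented $4$-manifolds with signature zero and the same Euler characteristic are twisted doubles of one $2$-handlebody, with gluing maps that are odd powers of one free isometry of order $4k$ (Theorem \ref{families}). For $k=1$ this gives the characterization of twisted doubles, with a gluing map of order four (Theorem \ref{main}). Proposition \ref{ordertwo} shows that four cannot be lowered to two.

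Several ingredients are adapted from earlier work. Neighborhoods of sphere systems in the middle level of a cobordism are the first step of the cork theorem \cite{CFHS, Mat}, and symmetric ones appear in Ladu's work on protocorks \cite{Lad}. Realizing a finite list of manifolds by the powers of one map follows the model of Melvin and Schwartz \cite{MS}. Rearranging the pieces of a manifold and of its mirror image is familiar from cut-and-paste theory \cite{KKNO}, and handles are moved across a splitting hypersurface in \cite{AM, B1}. Lemma \ref{hyperbolic} combines Mazur's construction \cite{Maz} with equivariant hyperbolization in the spirit of \cite{AKMR}.

\medskip
\section{Background}

Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation unless we say otherwise. We write $-W$ for $W$ with the opposite orientation, $\eu$ for the Euler characteristic and $\sigma$ for the signature. A \emph{$2$-handlebody} is a $4$-manifold built from handles of index at most two. A connected $2$-handlebody has connected boundary. We use \cite{GS} for standard handle theory.

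\subsection{Twisted doubles. }

Suppose that a union of boundary components of $V$ is identified with $-\partial P$, and let $f$ be a self-diffeomorphism of $\partial P$. Then $V \cup_f P$ denotes the manifold obtained by gluing $x \in \partial V$ to $f(x) \in \partial P$. The \emph{twisted double} of a $4$-manifold $W$ by a self-diffeomorphism $\varphi$ of $\partial W$ is
\[ D(W, \varphi) = W \cup_\varphi -W . \]
We call $W$ its \emph{half}, and allow it to be disconnected for the time being. Since $\eu(\partial W)=0$ and the signature is additive,
\begin{equation} \label{necessary}
\eu(D(W,\varphi)) = 2 \, \eu(W), \qquad \sigma(D(W,\varphi)) = 0 .
\end{equation}

\subsection{Sphere systems and round handles. } \label{round}

A \emph{sphere system} $S$ in a $4$-manifold $Z$ is a finite union of disjoint embedded oriented $2$-spheres in the interior of $Z$, each with trivial normal bundle. We write $Z/S$ for the result of surgery, which replaces a tubular neighborhood $S^2 \x D^2$ of each sphere by $D^3 \x S^1$. A $2$-sphere has only one framing up to homotopy. Hence $Z/S$ depends, up to diffeomorphism rel boundary, only on the isotopy class of $S$. Likewise, a diffeomorphism $f : Z \to Z'$ induces a diffeomorphism $Z/S \to Z'/f(S)$ that agrees with $f$ on the boundary. Surgery on a sphere lowers $\eu$ by two and is inverse to surgery on a circle.

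Two sphere systems $S$ and $S'$ in $Z$ determine a five-dimensional cobordism from $Z/S$ to $Z/S'$ with middle level $Z$. The spheres of $S$ are the belt spheres of its $2$-handles, and those of $S'$ are the attaching spheres of its $3$-handles.

Round handles are due to Asimov \cite{A}. In dimension five, an untwisted round $2$-handle is a copy of $S^1 \x D^2 \x D^2$ attached along $T^2 \x D^2$. By \cite[Lemma 2.1]{B2}, it is a cobordism of the above kind in which $S$ and $S'$ are single spheres that meet in two points of opposite sign. Surgery on either sphere turns a neighborhood of $S \cup S'$ into $T^2 \x D^2$, so the two ends differ only in the way this piece is glued.

\subsection{Two classical theorems. }

Let $M_g$ be the connected sum of $g$ copies of the nontrivial $S^2$-bundle over $S^2$. Its intersection form is odd and has signature zero, and $M_{g+1} \cong M_g \, \# \, S^2 \x S^2$ for $g \geq 1$.

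\begin{theorem}[Wall \cite{W1, W2}] \label{wall}
Let $M$ and $M'$ be closed simply-connected $4$-manifolds.
\begin{enumerate}
\item[(a)] If their intersection forms are isomorphic, then $M$ and $M'$ become diffeomorphic after taking connected sums with sufficiently many copies of $S^2 \x S^2$.
\item[(b)] If the form of $M$ is indefinite, then every automorphism of the form of $M \, \# \, S^2 \x S^2$ is induced by a diffeomorphism.
\end{enumerate}
\end{theorem}

\begin{theorem}[Myers \cite{My}, Thurston \cite{Th}] \label{myers}
Every free homotopy class of loops in a closed connected oriented $3$-manifold contains a knot whose complement has a complete hyperbolic metric of finite volume. All but finitely many Dehn surgeries on such a knot are hyperbolic.
\end{theorem}

\medskip
\section{Topology of round blocks} \label{blocks}

In dimension four one cannot in general remove a pair of intersection points of opposite sign, but one can always create such a pair. Any two patterns of intersections whose signs cancel can therefore be made equal. This suggests the following extension of an untwisted round $2$-handle.

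\begin{definition}
Let $Z$ be a connected $4$-manifold and $m \geq 2$. A \emph{round block of order $m$} in $Z$ is a collection of sphere systems $S^a$, indexed by $a \in \Z_m$, such that all the systems have the same number $n \geq 1$ of spheres, and any two of the spheres have algebraic intersection number zero. The manifolds $Z/S^a$ are the \emph{ends} of the block.
\end{definition}

\noindent Any two ends are thus joined by a cobordism with $n$ handles of index two and $n$ of index three, in which each $3$-handle goes over each $2$-handle algebraically zero times.

\subsection{Symmetries of round blocks. }

\begin{proposition} \label{symmetry}
Given a round block of order $m$ in $Z$, there are connected $4$-manifolds $V$ and $P$ with $\partial V = \partial Z \sqcup -\partial P$, and a diffeomorphism $\theta$ generating a free $\Z_m$ action on $\partial P$, such that
\[ Z/S^a \cong V \cup_{\theta^a} P \quad \text{rel } \partial Z, \ \text{ for every } a \in \Z_m . \]
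\end{proposition}

\begin{proof}
We may isotope the systems independently of each other, since this does not change the ends. So assume that their union has only transverse double points. Two spheres $s$ and $t$ from different systems then meet in as many positive points as negative ones. The complement of the union is connected, so there is an arc from $s$ to $t$ whose interior misses all the spheres. A finger move of $s$ along this arc is an isotopy of the system containing $s$. It adds one positive and one negative point to $s \cap t$ and changes no other intersection. Hence, for a large integer $q$, we can arrange that any two spheres from different systems meet in exactly $2q$ positive and $2q$ negative points.

Let $\Pi$ be a regular neighborhood of the union. It is the plumbing of trivial disk bundles over spheres determined by these numbers, and we build a symmetric model of it. Index the spheres by $\Z_m \x \{1, \ldots, n\}$, where the first coordinate records the system. Let the generator of $\Z_m$ act by lowering the first coordinate by one. Take a copy $E_s$ of $S^2 \x D^2$ for each index $s$, and let $\Z_m$ permute these copies by identity maps.

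Call $x = (s,t,\epsilon,l)$ a \emph{label} if $(s,t)$ is an \emph{ordered} pair of spheres from different systems, $\epsilon$ is a sign, and $1 \leq l \leq q$. The group $\Z_m$ acts freely on the spheres, and hence on the labels. For each label choose orientation preserving embeddings of the unit disk of $\C$, with images $\Delta_x$ in the base sphere of $E_s$ and $\Delta'_x$ in the base sphere of $E_t$. As the action is free, the disks can be chosen disjoint and the embeddings equivariant. Now identify $(z,w) \in \Delta_x \x D^2$ with
\[ (w,z) \in \Delta'_x \x D^2 \ \text{ if } \epsilon = + , \qquad (\bar{w}, \bar{z}) \in \Delta'_x \x D^2 \ \text{ if } \epsilon = - . \]
This creates an intersection point of sign $\epsilon$ between the two base spheres. Each unordered pair of spheres from different systems receives $2q$ points of each sign, so the result is $\Pi$.

The action descends to $\Pi$. A point of $\Pi$ lies either in exactly one $E_s$, or in the plumbing region of exactly one label. Both the $E_s$ and the labels are permuted freely, so the action is free. After rounding the corners equivariantly, we get a diffeomorphism $\Theta$ of $\Pi$ that generates a free $\Z_m$ action and satisfies $\Theta^a(S^a) = S^0$.

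Put $V = Z \setminus \operatorname{int} \Pi$, $P = \Pi / S^0$ and $\theta = \Theta|_{\partial \Pi}$. The manifold $V$ is connected, being a deformation retract of the complement of the spheres. The plumbing $\Pi$ is connected, and therefore so is $P$. Finally, $\Theta^a$ induces a diffeomorphism $\Pi / S^a \to P$ equal to $\theta^a$ on the boundary. Since $Z/S^a = V \cup \Pi/S^a$, the proposition follows.
\end{proof}

\subsection{Existence of round blocks. }

Let $\Lambda_g \subset H_2(M_g;\Z)$ be the span of the fibers of the $g$ summands. It is a direct summand of rank $g$ on which the intersection form vanishes. We call such a summand \emph{Lagrangian}.

\begin{lemma} \label{standard}
Let $X$ be a closed connected $4$-manifold with $\sigma(X)=0$, and write $\eu(X) = 2j+2$. For every sufficiently large $g$ there is a system $F$ of $g-j$ spheres in $M_g$, with homology classes in $\Lambda_g$, such that $M_g/F \cong X$.
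\end{lemma}

\begin{proof}
Note that $j$ is an integer, as $\eu \equiv \sigma \pmod 2$. Surger $X$ along circles that generate $\pi_1(X)$, and then take a connected sum with $M_1$. The result is simply-connected, with an odd indefinite form of signature zero. This form is isomorphic to that of some $M_h$ \cite{MH}. By Theorem \ref{wall}(a), connected sums with copies of $S^2 \x S^2$ turn the manifold into $M_g$, for any sufficiently large $g \geq 2$. Each of these connected sums is a surgery on a trivial circle. So $M_g$ is obtained from $X$ by surgery on disjoint circles, and the belt spheres form a system $F$ with $M_g/F \cong X$. Comparing Euler characteristics, we see that $F$ has $g-j$ spheres.

It remains to move the classes of these spheres into $\Lambda_g$. The form on $H = H_2(M_g;\Z)$ vanishes on their span. Let $L$ be a maximal subgroup containing this span on which the form vanishes. Then $L$ is a direct summand, and $L^\perp/L$ is unimodular of signature zero. An indefinite unimodular form has a nonzero vector of square zero \cite{MH}. By maximality $L^\perp/L = 0$, so $L$ is Lagrangian.

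The map $x \mapsto x \cdot x \bmod 2$ is a nonzero homomorphism on $H/L$. Hence there are classes $f_1, \ldots, f_g$ of odd square that project to a basis of $H/L$. Let $e_1, \ldots, e_g$ be the basis of $L$ with $e_i \cdot f_l = \delta_{il}$. Adding elements of $L$ to the $f_i$ changes their intersection matrix by an arbitrary symmetric integer matrix with even diagonal. So we can also arrange that $f_i \cdot f_l = \delta_{il}$. The fibers of the summands of $M_g$ and their sections of square $+1$ form a basis with the same intersection numbers. Thus an automorphism of the form takes $L$ to $\Lambda_g$. By Theorem \ref{wall}(b) it is induced by a diffeomorphism, and we replace $F$ by its image.
\end{proof}

\begin{remark} \rm
If two or more closed connected $4$-manifolds of signature zero have the same Euler characteristic, then the lemma exhibits them as the ends of a round block in $M_g$. By Proposition \ref{symmetry}, they differ by the powers of one periodic regluing. For homeomorphic simply-connected manifolds, this can even be done with a contractible $P$ \cite{MS}.
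\end{remark}

What we need is a relative version, in which the given manifold is the union of two ends.

\begin{proposition} \label{existence}
Let $X_1, \ldots, X_k$ be closed connected $4$-manifolds with signature zero and the same Euler characteristic. There are a connected $4$-manifold $Z$ with nonempty boundary, a diffeomorphism $\rho$ generating a free $\Z_{4k}$ action on $\partial Z$, and sphere systems $A_1, \ldots, A_k, B_1, \ldots, B_k$ that form a round block in $Z$, such that
\[ X_i \cong (Z/A_i) \cup_{\rho^{2i-1}} -(Z/B_i), \qquad i = 1, \ldots, k . \]
\end{proposition}

\begin{proof}
Write $\eu(X_i) = 2j+2$. Choose $r \geq |j|$ such that $r \equiv 0 \pmod{4k}$ if $j$ is even, and $r \equiv 1 \pmod{4k}$ if $j$ is odd. Let $Z_0$ be the boundary connected sum of $r$ copies of $S^2 \x D^2$.

There is a $\Z_{4k}$ action on $Z_0$ that is free on the boundary. If $j$ is even, start with the scalar action of the $4k$-th roots of unity on $D^4 \subset \C^2$. If $j$ is odd, start with their action on the second factor of $S^2 \x D^2$. In either case the number of remaining copies of $S^2 \x D^2$ is divisible by $4k$. We attach them equivariantly along orbits of small $3$-balls in the boundary. Let $\rho$ generate the resulting action.

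Divide the $r$ core spheres of $Z_0$ into a system $C$ of $(r+j)/2$ spheres and a system $C'$ of $(r-j)/2$ spheres. Each summand $S^2 \x D^2$ is surgered in exactly one of $Z_0/C$ and $Z_0/C'$. Hence $(Z_0/C) \cup_{\rm id} -(Z_0/C')$ is a connected sum of copies of $S^2 \x D^2 \cup D^3 \x S^1 = S^4$. Applying $\rho^u$ to the second piece, we obtain
\begin{equation} \label{sphere}
(Z_0/C) \cup_{\rho^u} -(Z_0/\rho^u(C')) \cong S^4 \quad \text{for every } u .
\end{equation}

Apply Lemma \ref{standard} to $X_1, \ldots, X_k$ and to $S^4$, with one large $g$. We get systems $F_1, \ldots, F_k$ of $g-j$ spheres and a system $F_0$ of $g$ spheres in $M_g$, with all classes in $\Lambda_g$, such that $M_g/F_i \cong X_i$ for $i \geq 1$ and $M_g/F_0 \cong S^4$. Let $Z = Z_0 \, \# \, M_g$, where the connected sum is taken away from all these spheres and their translates by $\rho$. Put
\[ A_i = F_i \cup C, \qquad B_i = F_0 \cup \rho^{2i-1}(C') . \]
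Each of these systems has $g + (r-j)/2$ spheres. Their classes lie in $H_2(Z_0;\Z) \oplus \Lambda_g$, on which the intersection form vanishes. So they form a round block. Finally,
\[ Z/A_i \cong (Z_0/C) \, \# \, X_i \quad \text{and} \quad Z/B_i \cong Z_0/\rho^{2i-1}(C') \]
rel boundary, and the claim follows from \eqref{sphere}.
\end{proof}

\medskip
\section{Constructions of twisted doubles} \label{constructions}

\subsection{Exchanging the reglued pieces. }

A union of two ends of a round block consists of the four pieces $V$, $P$, $-V$ and $-P$. If we group $V$ with $-P$ instead of $P$, then the two groups are mirror images of each other.

\begin{proposition} \label{exchange}
Let $S^a$, $a \in \Z_m$, be a round block in $Z$, and let $\rho$ generate a free $\Z_{2m}$ action on $\partial Z$. With $V$ and $P$ as in Proposition \ref{symmetry}, put $N = V \sqcup -P$. There is a diffeomorphism $\varphi$ generating a free $\Z_{2m}$ action on $\partial N$, such that $\varphi^2$ preserves both $\partial V$ and $\partial P$, and
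\[ D(N, \varphi^{2b+1}) \cong (Z/S^{b}) \cup_{\rho^{2b+1}} -(Z/S^{-b-1}) \quad \text{for every integer } b . \]
\end{proposition}

\begin{proof}
We have $\partial N = \partial Z \sqcup G_V \sqcup G_P$, where $G_V \subset \partial V$ and $G_P = \partial(-P)$ are both copies of the oriented manifold $-\partial P$. Define $\varphi$ by
\[ \rho : \partial Z \to \partial Z, \qquad {\rm id} : G_V \to G_P, \qquad \theta : G_P \to G_V . \]
The odd powers of $\varphi$ interchange $G_V$ and $G_P$, while $\varphi^2$ equals $\theta$ on each of them. Hence $\varphi$ generates a free $\Z_{2m}$ action.

The map $\varphi^{2b+1}$ equals $\theta^b$ from $G_V$ to $G_P$, and $\theta^{b+1}$ from $G_P$ to $G_V$. In $D(N,\varphi^{2b+1})$ the first half is $V \sqcup -P$ and the second is $-V \sqcup P$. The piece $V$ of the first half is glued to the piece $P$ of the second by $\theta^b$, and together they form $Z/S^b$. The piece $-P$ of the first half is glued to the piece $-V$ of the second by $\theta^{b+1}$. Read from $-V$ to $-P$, this gluing is $\theta^{-b-1}$, so these two pieces form $-(Z/S^{-b-1})$. The two remaining copies of $\partial Z$ are glued by $\rho^{2b+1}$.
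\end{proof}

\subsection{Trading $3$-handles for $1$-handles. }

A $3$-handle of one half becomes a $1$-handle when it is given to the other half. The next lemma does this on both sides at once and keeps the gluing map periodic.

\begin{lemma} \label{trading}
Let $N$ be a $4$-manifold without closed components, and let $\varphi$ generate a free $\Z_{2m}$ action on $\partial N$. Suppose that $\varphi^2$ preserves the boundary of each component of $N$. Then there are a $2$-handlebody $W$ and a diffeomorphism $\psi$ generating a free $\Z_{2m}$ action on $\partial W$, such that
\[ D(W, \psi^u) \cong D(N, \varphi^u) \quad \text{for every odd } u . \]
If one of these twisted doubles is connected, then so is $W$.
\end{lemma}

\begin{proof}
Choose a handle decomposition of $N$ without $4$-handles. The cocores $a_1, \ldots, a_p$ of the $3$-handles are disjoint properly embedded arcs, and removing their tubular neighborhoods leaves a $2$-handlebody. After an isotopy, their $2p$ endpoints lie in distinct orbits of $\varphi$. Let $R_{i,0} \cong [-1,1] \x D^3$ be a thin tubular neighborhood of $a_i$, with feet $h_i : \{\pm 1\} \x D^3 \to \partial N$. The embeddings $\varphi^l h_i$, for $l \in \Z_{2m}$ and $1 \leq i \leq p$, then have disjoint images.

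For even $l$, the two balls of $\varphi^l h_i$ lie on the same component of $N$, by the hypothesis on $\varphi^2$. By general position we can join the centers of these pairs of balls by disjoint arcs in $N$. Since $\varphi$ preserves orientation, the arcs thicken to disjoint tubes $R_{i,l} \cong [-1,1] \x D^3$ with feet $\varphi^l h_i$. For $l=0$ we keep the tubes already chosen. Let $N^\circ$ be the closure of the complement of all these tubes.

We claim that $N^\circ$ is a $2$-handlebody. This holds after the tubes $R_{i,0}$ are removed, and we remove the others one at a time. A $2$-handlebody is obtained from a collar of its boundary by attaching handles of index at least two. So any properly embedded arc in it is homotopic into the boundary rel endpoints. In dimension four such an arc is isotopic to a boundary parallel one. Removing its neighborhood amounts to a boundary connected sum with $S^2 \x D^2$, which proves the claim.

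Let $W$ be obtained from $N^\circ$ by attaching a $1$-handle $R_{i,l} \cong [-1,1] \x D^3$ along $\varphi^l h_i$, for each $i$ and each odd $l$. This is again a $2$-handlebody. Its boundary is obtained from $\partial N$ by removing the balls of $\varphi^l h_i$ and inserting the side $T_{i,l} \cong [-1,1] \x S^2$ of $R_{i,l}$, for all $i$ and all $l$, even or odd. Define $\psi$ to be $\varphi$ outside the balls, and to send $T_{i,l}$ to $T_{i,l+1}$ by the identity. With corners rounded equivariantly, $\psi$ generates a free $\Z_{2m}$ action.

Now fix an odd $u$, and consider $D(N,\varphi^u)$. For even $l$, the tube $R_{i,l}$ of the first half meets the second half along $\varphi^{l+u} h_i$. The tube $R_{i,l}$ of the second half meets the first half along $\varphi^{l-u} h_i$. As $l$ runs over the even residues, both $l+u$ and $l-u$ run over the odd ones. So if we give every tube to the opposite half, the new halves are $W$ and $-W$. They are glued by $\varphi^u$ outside the balls. For $l$ of either parity, the side $T_{i,l}$ of the first half is glued by the identity to the side $T_{i,l+u}$ of the second. The gluing map is therefore $\psi^u$.

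Lastly, every component of $W$ has connected boundary, so it is glued to exactly one component of $-W$ and forms a closed manifold with it. If the twisted double is connected, $W$ can have only one component.
\end{proof}

\subsection{Hyperbolic boundaries. }

\begin{lemma} \label{hyperbolic}
Let $W$ be a connected $2$-handlebody, and let $\psi$ generate a free $\Z_d$ action on $Y = \partial W$. There are a connected $2$-handlebody $W'$ with hyperbolic boundary and an isometry $\psi'$ generating a free $\Z_d$ action on $\partial W'$, such that
\[ D(W', \psi'^{\,u}) \cong D(W, \psi^u) \quad \text{for every } u . \]
\end{lemma}

\begin{proof}
Let $Q = Y/\psi$. Attach a $1$-handle to $Q \x [0,1]$, with both feet in a small ball of $Q \x \{1\}$. In the new boundary component $Q \, \# \, S^1 \x S^2$, let $c$ be a circle that runs once over the handle and closes up in that ball. By Theorem \ref{myers} there is a framed knot $K$, freely homotopic to $c$, such that surgery on $K$ gives a hyperbolic manifold $Q'$. Attaching a $2$-handle along $K$, we get a cobordism from $Q$ to $Q'$.

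The homomorphism $\pi_1(Q) \to \Z_d$ that defines the covering $Y \to Q$ extends over this cobordism, if we send $c$ to zero. Let $U$ be the corresponding cover. It is a cobordism from $Y$ to a connected $3$-manifold $Y'$, and $\psi$ extends to a deck transformation $\Psi$ of $U$. The restriction $\psi' = \Psi|_{Y'}$ generates a free $\Z_d$ action by isometries of the metric pulled back from $Q'$. The cobordism $U$ has $d$ handles of index one, and $d$ handles of index two attached along the lifts of $K$. These lifts are homotopic to the lifts $c_1, \ldots, c_d$ of $c$. Each $c_l$ runs once over the $l$-th $1$-handle and misses the others.

We claim that the double $U \cup_{\rm id} -U$ along $Y'$ is diffeomorphic to $Y \x [0,1]$, by a map that is the identity on both ends. Indeed, $U \x [0,1]$ is a cobordism rel boundary from $Y \x [0,1]$ to this double. Its handles are those of $U$ times an interval. The attaching circles of the $2$-handles now lie in a $4$-manifold, where homotopic links are isotopic. So they can be moved to $c_1, \ldots, c_d$. All the handles then cancel, whatever the framings are, and the claim follows.

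Put $W' = W \cup U$, which is a connected $2$-handlebody with boundary $Y'$. Applying $\Psi^u$ to the first copy of $U$ and the identity to the second gives a diffeomorphism
\[ U \cup_{\psi'^{\,u}} -U \longrightarrow U \cup_{\rm id} -U \cong Y \x [0,1] . \]
It equals $\psi^u$ on the first end and the identity on the second. Gluing $W$ and $-W$ to the two ends yields $D(W',\psi'^{\,u}) \cong D(W,\psi^u)$.
\end{proof}

\medskip
\section{$4$-manifolds with signature zero} \label{applications}

Any finitely many closed oriented $3$-manifolds have Heegaard splittings of the same genus, so they are twisted doubles of one handlebody. In dimension four the same is true as soon as \eqref{necessary} allows it.

\begin{theorem} \label{families}
Closed connected oriented smooth $4$-manifolds $X_1, \ldots, X_k$ are twisted doubles of one and the same $4$-manifold if and only if they have signature zero and equal Euler characteristics. In that case there are a connected $2$-handlebody $W$ with hyperbolic boundary and an isometry $\varphi$ generating a free $\Z_{4k}$ action on $\partial W$, such that
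\[ X_i \cong D(W, \varphi^{2i-1}), \qquad i = 1, \ldots, k . \]
\end{theorem}

\begin{proof}
The conditions are necessary by \eqref{necessary}. Suppose that they hold, and take $Z$, $\rho$, $A_i$ and $B_i$ from Proposition \ref{existence}. Index the round block by $\Z_{2k}$ as follows:
\[ S^{i-1} = A_i, \qquad S^{-i} = B_i, \qquad i = 1, \ldots, k . \]
Each residue is used exactly once. Proposition \ref{exchange}, with $m=2k$ and $b=i-1$, gives a manifold $N$ and a generator $\varphi_0$ of a free $\Z_{4k}$ action on $\partial N$ with
\[ D(N, \varphi_0^{2i-1}) \cong (Z/A_i) \cup_{\rho^{2i-1}} -(Z/B_i) \cong X_i . \]
The components of $N$ are $V$ and $-P$, and $\varphi_0^2$ preserves the boundary of each. The exponents $2i-1$ are odd and the $X_i$ are connected. So Lemma \ref{trading} replaces $N$ by a connected $2$-handlebody, without changing these twisted doubles. Lemma \ref{hyperbolic} then makes the boundary hyperbolic and the gluing map an isometry.
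\end{proof}

The case $k=1$ answers the question we began with.

\begin{theorem} \label{main}
For a closed connected oriented smooth $4$-manifold $X$, the following are equivalent:
\begin{itemize}
\item The signature of $X$ is zero.
\item $X$ is a twisted double.
\item $X \cong W \cup_\varphi -W$, where $W$ is a connected $2$-handlebody with hyperbolic boundary and $\varphi$ is an orientation preserving isometry generating a free $\Z_4$ action on $\partial W$.
\end{itemize}
\end{theorem}

\begin{example} \rm
A closed oriented hyperbolic $4$-manifold is conformally flat, so its signature is zero and it is a twisted double. Its simplicial volume is positive, so it has no open book \cite{Ka}. For simply-connected examples, take the infinitely many exotic copies of $\#_9 (\CP \# \CPb)$ constructed by Baykur and Hamada \cite{BH}. Any finite number of them, together with the standard manifold, come from one half and the powers of one isometry.
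\end{example}

\begin{remark} \rm
Theorem \ref{families} does not extend to arbitrary infinite families. By the Mayer--Vietoris sequence, $b_1(D(W,\varphi)) \leq 2 \, b_1(W) + b_0(\partial W)$. On the other hand, connected sums of copies of $S^1 \x S^3 \, \# \, S^2 \x S^2$ all have $\eu = 2$ and $\sigma = 0$, and their first Betti numbers are unbounded.
\end{remark}

One might hope to glue by an involution, as in the cork theorem. This is not possible in general, even if no condition is imposed on the half.

\begin{proposition} \label{ordertwo}
There are closed simply-connected $4$-manifolds of signature zero that are not diffeomorphic to any $D(W,\varphi)$ with $\varphi^2 = {\rm id}$.
\end{proposition}

\begin{proof}
If $\varphi = \varphi^{-1}$, then interchanging the two copies of $W$ defines an orientation reversing diffeomorphism of $D(W,\varphi)$. So it suffices to find an example that has no such diffeomorphism. Take a simply-connected algebraic surface with signature $s>0$ and $b^+ > 1$ \cite{MT}, and let $X$ be its blow-up at $s$ points. Then $\sigma(X)=0$, and $X$ has a nonzero Seiberg--Witten invariant because it is K\"ahler. The manifold $-X$ also has $b^+>1$, but it contains an embedded sphere of self-intersection $+1$. Hence its Seiberg--Witten invariants vanish \cite[Section 2.4]{GS}, and $X$ is not diffeomorphic to $-X$.
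\end{proof}

Our construction leaves one order undecided, since both Proposition \ref{exchange} and Lemma \ref{trading} use that the order is even.

\noindent \textbf{Question 1:} Is every closed oriented $4$-manifold of signature zero a twisted double with a gluing map of order three?

We have also made no attempt to control the fundamental group or the geometry of the half. In view of the decompositions in \cite{AM, B1}, we ask:

\noindent \textbf{Question 2:} Can the half in Theorem \ref{main} always be chosen to be a Stein domain?

\end{document}
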